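\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
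\newtheorem{remark}[theorem]{Remark}

\title{Enumerative $P=W$ in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chiarello, Hausel and Szenes expressed $P=W$ as a system of equations for intersection numbers on the compactified moduli space of Higgs bundles, and solved the top defect part of this system for the classes $\beta^k$ in rank $2$. We prove that, in every rank and coprime degree, the perverse filtration of the compactified Hitchin system equals the Chern filtration. This determines the weights of the solutions of the whole system, for all classes, and shows that their top defect parts are unique. The key step is that equivariant integrals vanish on tautological classes whose weight is less than the dimension. The argument does not use $P=W$, and gives an enumerative proof of it. In rank $2$ we also find a closed formula for the complete lifts of $\beta^k$, and prove the two numbered conjectures of Chiarello, Hausel and Szenes.
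\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moduli spaces of Higgs bundles}

Fix a smooth complex projective curve $C$ of genus $g\ge2$, with canonical bundle $K$ and Jacobian $J$, and coprime integers $n\ge2$ and $d$. We write $\M(\SL_n)$ for the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $n$, with fixed determinant of degree $d$ and with $\operatorname{Tr}\Phi=0$. Our subject is the $\PGL_n$-Higgs moduli space
\[
\M=\M(\SL_n)/J[n],\qquad \dim\M=2N,\qquad N=(n^2-1)(g-1).
\]
The torus $\T=\C^\times$ acts on $\M$ by scaling $\Phi$. Cohomology is taken with complex coefficients, and $u\in H^2_\T(\mathrm{pt})$ is the first Chern class of the character of weight one.

\subsection{Tautological classes and their weights}\label{sec:taut}

Let $\bE$ be a $\T$-equivariant universal bundle. The \emph{tautological classes of weight $k$} are the K\"unneth components, in $H^*_\T(\M)$, of the degree $2k$ part of $\ch(\bE)e^{-c_1(\bE)/n}$, for $k\ge2$. We give $u$ the weight $0$. The \emph{Chern filtration} $\CC_wH^*_\T(\M)$ is the span of the monomials of weight at most $w$ in $u$ and the tautological classes. Its image in any quotient ring is also denoted by $\CC_w$.

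We will use three facts about these classes.
\begin{enumerate}
\item[(T1)] They generate $H^*(\M)$ \cite{Mar}. Since $H^*_\T(\M)$ is a free $\C[u]$-module whose reduction modulo $u$ is $H^*(\M)$ \cite{HRV2}, they generate $H^*_\T(\M)$ over $\C[u]$. In particular, $H^2(\M)$ is spanned by one class $\alpha$, of weight $2$.
\item[(T2)] The weight defines a ring grading $H^*(\M)=\bigoplus_wH^*(\M)_w$. If $W$ is Deligne's weight filtration of the character variety, then $W_{2w}=W_{2w+1}=\CC_wH^*(\M)$ \cite{Sh}.
\item[(T3)] The curious Hard Lefschetz theorem holds: $\alpha^l\colon H^j(\M)_{N-l}\to H^{j+2l}(\M)_{N+l}$ is bijective for $l\ge0$ \cite{Me}. (It is stated there for $\GL_n$, where the cohomology has the additional tensor factor $H^*((\C^\times)^{2g})$.)
\end{enumerate}

\subsection{The Hitchin map and its compactification}

The Hitchin map $\h\colon\M\to\A\cong\C^N$ is proper and $\T$-equivariant. The quotient
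\[
\cM=\big(\M\times\C\setminus\h^{-1}(0)\times\{0\}\big)/\T=\M\sqcup Z
\]
is a projective orbifold, and $\h$ extends to a map from $\cM$ to a weighted projective space $\overline\A$ \cite{Ha,HRV2,dC}. The divisor $Z$ is the preimage of $\overline\A\setminus\A$. The Kirwan maps from $H^*_\T(\M)$ to $H^*(\cM)$ and to $H^*(Z)$ are surjective, so both rings carry a Chern filtration. The image $\eta$ of $u$ is a positive multiple of $[Z]$, and is pulled back from an ample class on $\overline\A$.

For a proper map $f\colon X\to Y$, the \emph{perverse filtration} $P_kH^*(X)$ is the image of the cohomology of ${}^{\mathfrak p}\tau_{\le k+\dim Y}Rf_*\C$. We apply this to the Hitchin maps of $\M$, $\cM$ and $Z$. By (T2), the $P=W$ theorem says that $P_wH^*(\M)=\CC_wH^*(\M)$.

\subsection{The enumerative $P=W$ problem}

Let $x\in H^j(\M)_w$, and put $m=N+w-j$. Chiarello, Hausel and Szenes \cite[Proposition 2.1, Theorem 2.2, Remark 2.3]{CHS} showed that $P=W$ amounts to finding lifts $\widetilde x\in H^j(\cM)$ of such classes with
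\begin{equation}\label{enum}
\int_Z\eta^{m}\,\widetilde x\,z=0\qquad\text{for all }z\in H^*(Z).
\end{equation}
They proposed to find these lifts from the equivariant intersection numbers of $\M$.

The \emph{defect} of a monomial is its cohomological degree minus its weight. By the \emph{top defect equations} we mean \eqref{enum} for the monomials $z$ of weight $2N-w$ only. The main result of \cite{CHS} on this problem, Theorem 4.1 there, solves the top defect equations for $n=2$ and $x=\beta^k$, where $\beta$ is the generator of degree $4$. We treat all the equations, for all classes and in all ranks.

\begin{theorem}\label{main}
For all coprime $n$ and $d$, and all $w$,
\[
P_wH^*(\cM)=\CC_wH^*(\cM)\qquad\text{and}\qquad P_wH^*(Z)=\CC_wH^*(Z).
\]
In particular, these two perverse filtrations are multiplicative.
\end{theorem}

\begin{theorem}\label{lifts}
Let $0\ne x\in H^j(\M)_w$. Then $m=N+w-j\ge0$, and the following hold.
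\begin{enumerate}
\item There is a lift $\widetilde x$ of $x$ satisfying \eqref{enum}, and every such lift lies in $\CC_wH^j(\cM)$.
\item A lift $x'\in\CC_wH^j(\cM)$ of $x$ satisfies the top defect equations if and only if $x'-\widetilde x\in\eta\,\CC_{w-1}H^{j-2}(\cM)$.
\end{enumerate}
\end{theorem}

Thus a top defect solution is unique up to terms of larger defect, and it can always be completed by such terms to a solution of \eqref{enum}. The only enumerative input is the following property of the equivariant integral $\oint_\M$, whose definition is recalled in Section \ref{sec:int}.

\begin{theorem}\label{vanishing}
We have $\oint_\M x=0$ for every $x\in\CC_{2N-1}H^*_\T(\M)$. Consequently $\int_{\cM}$ vanishes on $\CC_{2N-1}H^*(\cM)$.
\end{theorem}

The $P=W$ theorem was proved in rank $2$ in \cite{dCHM}, and in all ranks in \cite{MS,HMMS,MSY}; see \cite{Su} for reductive groups. The bare existence of solutions of \eqref{enum} follows from it, and is not new. However, $P=W$ controls a class on $\cM$ only modulo $\eta$, and to our knowledge Theorem \ref{main} and the remaining assertions of Theorem \ref{lifts} are new even for $n=2$. We do not use $P=W$, and we obtain it along the way. Besides Theorem \ref{vanishing} and (T1)--(T3), the proof needs only the Hodge theory of a general projective map. It uses no support theorem and no information on the singular Hitchin fibres.

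Perverse and Chern filtrations have also been compared for affine Springer fibres \cite{OY} and for sheaves on del Pezzo surfaces \cite{KLMP,dP}. An equality of the two forces integrals of small weight to vanish (cf.\ \cite{KLMP}); our argument runs in the opposite direction. For moduli of stable bundles, a vanishing theorem of this type, with a different bound, is due to Lim, Moreira and Pi \cite{LMP}. The idea of playing parabolic wall-crossing against Hecke transformations is taken from Szenes and Trapeznikova \cite{ST}; see also \cite{Mo}. The action of Hecke operators on tautological classes is central to \cite{HMMS}.

\subsection{Contents of the paper}

In Section \ref{sec:pc} we deduce Theorems \ref{main} and \ref{lifts} from Theorem \ref{vanishing}. The proof is an induction on the cohomological degree, based on the Hodge--Riemann relations.

In Section \ref{sec:int} we prove Theorem \ref{vanishing}, together with its parabolic version. We show that the integral annihilates the image of a certain Hecke operator on classes of small weight, and that this operator becomes bijective once $u$ is inverted.

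In Section \ref{sec:two} we return to rank $2$. Theorem \ref{beta} gives a complete solution of \eqref{enum} for $\beta^k$ in closed form; we have no such formula for general classes. Theorems \ref{conjone} and \ref{conjtwo} prove Conjectures 1 and 2 of \cite{CHS} on the classes $\beta^{k-h}\gamma^h$.

\section{The perverse filtration of the compactification}\label{sec:pc}

In this section we assume Theorem \ref{vanishing}.

\subsection{Hodge theory of the compactified Hitchin map}

Put $H=H^*(\cM)$ and $\Gr_k^j=P_kH^j/P_{k-1}H^j$. Let $i\colon\M\to\cM$ be the inclusion. By (T1), the map $i^*$ is onto and its kernel is $\eta H$. Since perverse truncation commutes with open restriction, $i^*P_kH\subset P_kH^*(\M)$.

Choose an ample class $\lambda\in H^2$. As $H^2$ is spanned by $\alpha$ and $\eta$, we have $\lambda\in\CC_2$, and $i^*\lambda$ is a nonzero multiple of $\alpha$. We recall the following results of de Cataldo and Migliorini \cite[\S2.1]{dCM}. They apply to orbifolds by \cite[Theorems 2.3.1 and 2.3.3]{dCM}.

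\begin{enumerate}
\item[(H1)] The filtration $P$ has a splitting $H=\bigoplus_kH_k$ by graded $\C[\eta]$-submodules, and $\eta^l\colon H_k^{N+k-l}\to H_k^{N+k+l}$ is bijective for $l\ge0$.
\item[(H2)] We have $\lambda P_k\subset P_{k+2}$, and $\lambda^l\colon\Gr^j_{N-l}\to\Gr^{j+2l}_{N+l}$ is bijective for $l\ge0$. The same holds for the perverse filtration of $H^*(\M)$.
\item[(H3)] The Poincar\'e pairing vanishes on $P_k\times P_{2N-k-1}$ and induces a perfect pairing of $\Gr_k$ with $\Gr_{2N-k}$.
\item[(H4)] The $P_kH^j$ are Hodge substructures. For $k\le N$ and $j\le N+k$ put
\[
\Pi_k^j=\ker\lambda^{N-k+1}\cap\ker\eta^{N+k-j+1}\subset\Gr_k^j,
\]
and put $\Pi^j_k=0$ otherwise. Then $\Gr$ is the orthogonal direct sum of the modules $\C[\lambda,\eta]\,\Pi_k^j$. If $v\in P_kH^j$ has pure Hodge type and represents a nonzero element of $\Pi_k^j$, then
\[
\int_{\cM}v\,\bar v\,\lambda^{N-k}\eta^{N+k-j}\ne0.
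\]
\end{enumerate}

We summarize (H1) by saying that $H_k$ is a \emph{Lefschetz module with centre} $N+k$. A nonzero $v\in H^j_k$ is \emph{$\eta$-primitive} if $j\le N+k$ and $\eta^{N+k-j+1}v=0$. The $\eta$-primitive classes span a complement of $\eta H_k$ in $H_k$. Note also that $P_k\cap\eta H=\eta P_k$.

\subsection{Comparison of the two filtrations}

\begin{lemma}\label{hr}
Suppose that $P_kH^{j'}=\CC_kH^{j'}$ for all $k$ and all $j'<j$. Then $\CC_wH^j\subset P_wH^j$ for all $w$.
\end{lemma}

\begin{proof}
Take K\"unneth components in a basis of $H^*(C)$ adapted to the Hodge decomposition. This shows that $\CC_wH^j$ is spanned by classes of pure Hodge type and is stable under conjugation. Let $v$ be such a class, and suppose that $v\in P_k\setminus P_{k-1}$ with $k>w$.

Let $O\subset\Gr$ be the sum of the modules $\C[\lambda,\eta]\,\Pi_{k'}^{j'}$ with $j'<j$. By (H3) and (H4), the pairing is nondegenerate on $O$, the space $\Pi_k^j$ is orthogonal to $O$, and
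\[
\Gr_k^j=\Pi_k^j\oplus(O\cap\Gr_k^j).
\]
The space $O\cap\Gr_{2N-k}$ is spanned by the classes of elements $\lambda^a\eta^bz$ with $z\in P_{2N-k-2a}H^{j'}$ and $j'<j$. By hypothesis these elements lie in $\CC_{2N-k}$. Their products with $v$ have weight at most $2N-k+w<2N$, and so integrate to zero by Theorem \ref{vanishing}. Hence the class of $v$ is orthogonal to $O$, and is therefore a nonzero element of $\Pi_k^j$.

Now (H4) says that $v\bar v\lambda^{N-k}\eta^{N+k-j}$ has a nonzero integral. Its weight is at most $2w+2(N-k)<2N$, which contradicts Theorem \ref{vanishing}.
\end{proof}

\begin{lemma}\label{count}
Suppose that $P_kH^{j'}(\M)=\CC_kH^{j'}(\M)$ for all $k$ and all $j'<j$. Then $\dim P_kH^j(\M)\le\dim\CC_kH^j(\M)$ for all $k$.
\end{lemma}

\begin{proof}
Let $V=\bigoplus V_w^j$ be either $H^*(\M)$ with its weight grading, or $\Gr^PH^*(\M)$, and put $b_w^j=\dim V_w^j$. By (T3) and (H2), in both cases $\alpha^l\colon V^j_{N-l}\to V^{j+2l}_{N+l}$ is bijective.

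Let $k\le N$. Then $\alpha^{N-k}$ is injective on $V_w^j$ for $w\le k$. For $w>k$ it maps $V_w^j$ onto $V^{j+2(N-k)}_{w+2(N-k)}\cong V^{j-2(w-k)}_{2k-w}$. Thus
\[
\operatorname{rank}\big(\alpha^{N-k}|_{V^j}\big)=\sum_{w\le k}b_w^j+\sum_{w>k}b^{\,j-2(w-k)}_{2k-w}.
\]
The last sum involves only degrees less than $j$, so it is the same in both cases. The rank of a filtered map is at least the rank of its associated graded map. Hence the left side is at least as large for $H^*(\M)$ as for $\Gr^PH^*(\M)$, which gives the inequality.

For $k>N$ the two dimensions are equal, because
\[
\sum_{w\le k}b_w^j=\dim H^j(\M)-\sum_{w>k}b^{\,j-2(w-N)}_{2N-w}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $j$ that $P=\CC$ on both $H^j(\cM)$ and $H^j(\M)$. There is nothing to prove for $j<0$. Assume the statement in degrees less than $j$. Lemma \ref{hr} gives $\CC_wH^j\subset P_wH^j$, and so
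\[
\CC_wH^j(\M)=i^*\CC_wH^j\subset i^*P_wH^j\subset P_wH^j(\M).
\]
By Lemma \ref{count} these inclusions are equalities. This is $P=W$ in degree $j$. Given $v\in P_wH^j$, we can therefore choose $c\in\CC_wH^j$ with $i^*c=i^*v$. Then
\[
v-c\in P_wH^j\cap\eta H=\eta P_wH^{j-2}=\eta\,\CC_wH^{j-2}\subset\CC_wH^j,
\]
which completes the induction.

The restriction $H\to H^*(Z)$ is onto, and by Poincar\'e duality its kernel is $\ker\eta$. So $H^*(Z)$ is the direct sum of the modules $H_k/(H_k\cap\ker\eta)$, which are Lefschetz modules with centres $N-1+k$. Statement (H1) for the map $Z\to\overline\A\setminus\A$ splits the perverse filtration of $H^*(Z)$ into Lefschetz modules with the same centres.

Now a degree preserving $\C[\eta]$-linear map from a Lefschetz module with centre $c$ to one with centre $c'>c$ is zero. Indeed, a primitive class of degree $j$ in the source is killed by $\eta^{c-j+1}$, which is injective in degree $j$ on the target. Hence the two decompositions define the same increasing filtration. So $P_wH^*(Z)$ is the image of $P_wH=\CC_wH$.
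\end{proof}

\subsection{The lifts}

\begin{proof}[Proof of Theorem \ref{lifts}]
By Poincar\'e duality, \eqref{enum} says that $\eta^{m+1}\widetilde x=0$ in $H$. For $v\in H$, let $v_k$ be its component in $H_k$.

Choose a lift $v\in\CC_wH^j=P_wH^j$ of $x$. Replace each $v_k$ by its $\eta$-primitive part, and call the result $\widetilde x$. This is again a lift of $x$. Since $x\notin\CC_{w-1}$, we have $\widetilde x_w\ne0$, and so $m\ge0$. Each nonzero $\widetilde x_k$ is killed by $\eta^{N+k-j+1}$ and has $k\le w$. Thus $\eta^{m+1}\widetilde x=0$.

For $k>w$, the map $\eta^{m+1}$ is injective on $H_k^j$, because $m+1\le N+k-j$. So every solution of \eqref{enum} lies in $P_w=\CC_w$. This proves (1).

The ``if'' part of (2) follows from Theorem \ref{vanishing}. Conversely, let $x'$ satisfy the top defect equations, and put $v=x'-\widetilde x\in P_w\cap\eta H$. The class $\eta^{m+1}v$ pairs to zero with the monomials of weight $2N-w$ by assumption, and with those of smaller weight by Theorem \ref{vanishing}. It is therefore orthogonal to $\CC_{2N-w}=P_{2N-w}$, and lies in $P_{w-1}$ by (H3). So $\eta^{m+1}v_w=0$. As $v_w\in\eta H_w$, this forces $v_w=0$. Hence $v\in P_{w-1}\cap\eta H=\eta\,\CC_{w-1}$.
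\end{proof}

\begin{remark}
The bound in Theorem \ref{vanishing} is sharp, since $\int_{\cM}\lambda^N\eta^N>0$. Complete solutions of \eqref{enum} are not unique in general. For $n=2$ one may add $\eta^2$ to a lift of $\beta$, because $\eta^{N+1}=0$.
\end{remark}

\section{Equivariant integration on $\M$}\label{sec:int}

For a smooth $\T$-variety $X$ with compact fixed locus, the equivariant integral \cite{HP} is
\[
\oint_Xx=\sum_{F\in\pi_0(X^\T)}\int_F\frac{x|_F}{e_\T(N_F)}\in\C[u,u^{-1}].
\]
It is multiplicative on products. By the localization theorem, $\oint_Yf_*x=\oint_Xx$ for a proper equivariant map $f\colon X\to Y$ of such varieties. We set $\oint_\M=n^{-2g}\oint_{\M(\SL_n)}$.

\subsection{Parabolic Higgs bundles}

To argue by induction on the rank, we enlarge the class of moduli spaces. Let $n\ge1$ and $d$ be arbitrary, and let $D\subset C$ be finite. A \emph{parabolic Higgs bundle} is a bundle $E$ of rank $n$ and degree $d$, with full flags $E_p=E_p^1\supset\dots\supset E_p^{n+1}=0$ for $p\in D$, and with a map $\Phi\colon E\to E\otimes K(D)$ whose residue at $p$ sends $E_p^i$ into $E_p^{i+1}$.

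Stability depends on parameters $0\le a_{p,1}<\dots<a_{p,n}<1$ attached to the lines $E^i_p/E^{i+1}_p$. These are \emph{generic} if they lie on none of the \emph{walls}
\[
\frac1{n'}\Big(d'+\sum_{p}\sum_{i\in I_p}a_{p,i}\Big)=\frac1n\Big(d+\sum_{p,i}a_{p,i}\Big),
\qquad 0<n'<n,\quad d'\in\Z,\quad |I_p|=n'.
\]
For $D=\emptyset$ this means that $n$ and $d$ are coprime. For generic parameters, the moduli space $\M_D^d$ of stable objects is smooth, with a proper Hitchin map, and
\[
\dim\M_D^d=2n^2(g-1)+2+|D|\,n(n-1);
\]
see \cite{Yo} and \cite[\S\S2--3]{Th}. It has a $\T$-equivariant universal family $\bE$. If $q\in D$, we obtain one by requiring $\bE^1_q/\bE^2_q$ to be trivialized, which makes the family rigid.

Let $R_D$ be the free graded commutative algebra on symbols
\[
\mathsf a_k,\quad \mathsf b_{k,l},\quad x_{p,i}\qquad(k\ge1,\ 1\le l\le2g,\ p\in D,\ 1\le i\le n)
\]
over the ring $\C[u][x_1,\dots,x_n]^{S_n}/(x_1+\dots+x_n)$, where the $\mathsf b_{k,l}$ are odd. We give $\mathsf a_k$ and $\mathsf b_{k,l}$ the weight $k$, all the $x$'s the weight $1$, and $u$ the weight $0$. The largest weight of a monomial in $F$ is denoted by $\wt F$.

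An equivariant family $\E$ parametrized by $S$ defines a ring homomorphism $F\mapsto F(\E)$ from $R_D$ to $H^*_\T(S)$, as follows. Put $\xi=c_1(\E|_{S\times\mathrm{pt}})/n$. The $x_i+\xi$ are the Chern roots of $\E|_{S\times\mathrm{pt}}$, we have $x_{p,i}+\xi=c_1(\E_p^i/\E_p^{i+1})$, and
\[
\big[\ch(\E)e^{-\xi}\big]_{2k}=\sum_i\frac{x_i^k}{k!}\otimes1+\sum_l\mathsf b_{k,l}\otimes e_l+\mathsf a_k\otimes\omega .
\]
Here $e_l$ is a basis of $H^1(C)$ and $\omega$ is the class of a point. Tensoring $\E$ by a line bundle from $S$ does not change $F(\E)$. We write $\oint_{\M_D^d}F$ for $\oint_{\M^d_D}F(\bE)$.

\begin{theorem}\label{parvan}
For generic parameters, $\oint_{\M_D^d}F=0$ whenever $\wt F<\dim\M_D^d$.
\end{theorem}

\subsection{Wall-crossing}

\begin{proposition}\label{wall}
Assume Theorem \ref{parvan} in ranks less than $n$, and let $D\ne\emptyset$. If $\wt F\le\dim\M_D^d$, then $\oint_{\M_D^d}F$ does not depend on the generic parameters.
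\end{proposition}

Note that equality is allowed in this bound.

\begin{proof}
It is enough to compare the moduli spaces $\M^-$ and $\M^+$ on the two sides of a single wall. We use their description by Thaddeus \cite[\S\S4--6]{Th}. All its constructions are natural, and hence $\T$-equivariant.

The wall determines moduli spaces $\M'$ and $\M''$ with generic parameters, of ranks $n'+n''=n$. Let $\bE'$ and $\bE''$ be their universal families, normalized at a point $q\in D$ as above. On $B=\M'\times\M''$, the extensions of $\bE''$ by $\bE'$ form a vector bundle
\[
U^-=\mathbf R^1\pi_*\big[\mathrm{ParHom}(\bE'',\bE')\to\mathrm{SParHom}(\bE'',\bE')\otimes K(D)\big],
\]
where $\pi\colon B\times C\to B$ is the projection, and the second term is twisted by the character of weight one. The other direct images vanish. Exchanging $\bE'$ and $\bE''$ gives a bundle $U^+$, which is dual to $U^-$ up to this character. Both have rank $r=n'n''(2g-2+|D|)\ge2$, and
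\[
\dim\M^\pm=\dim B+2(r-1).
\]
Put $X=\bP U^-\times_B\bP U^+$. Let $\zeta_\pm$ be the first Chern classes of the two hyperplane bundles $\OO_\pm(1)$, and let $\zeta=\zeta_-+\zeta_+$.

The blow-ups of $\M^\pm$ along $\bP U^\pm$ are the same variety $\widetilde\M$. Its exceptional divisor $\iota\colon Y\to\widetilde\M$ is the incidence divisor in $X$, whose class in $X$ is $\zeta+u$. The pullbacks $\bE^\pm$ to $\widetilde\M$ of suitable universal families are related by an elementary modification:
\[
0\to\E'\to\bE^-|_Y\to\E''\to0,\qquad \bE^+=\ker(\bE^-\to\iota_*\E'').
\]
Here $\E'=\bE'\otimes\OO_-(1)\otimes L$ and $\E''=\bE''\otimes L$ for a line bundle $L$ on $Y$. The family $\bE^+|_Y$ is an extension of $\E'$ by $\E''(-Y)$. Comparing it with the universal extension on $\bP U^+$ gives $c_1(\OO(-Y)|_Y)=\zeta$.

\emph{Step 1: the difference of the integrals.} Let $e^z$ stand for a formal line bundle with first Chern class $z$, and put $\varphi(z)=F(\bE'\otimes e^z\oplus\bE'')\in H^*_\T(B)[z]$. We claim that
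\begin{equation}\label{jump}
F(\bE^+)-F(\bE^-)=\iota_*\delta,\qquad\delta=\frac{\varphi(\zeta_-)-\varphi(-\zeta_+)}{\zeta_-+\zeta_+},
\end{equation}
where the division is performed on polynomials.

More generally, let $F$ be any polynomial in the K\"unneth components of the Chern character and the Chern classes of the flag lines, and put $\psi(z)=F(\E'\oplus\E''\otimes e^z)$. Then $F(\bE^-)|_Y=\psi(0)$ and $F(\bE^+)|_Y=\psi(\zeta)$. We check that
\[
F(\bE^+)-F(\bE^-)=\iota_*\frac{\psi(0)-\psi(\zeta)}{\zeta}.
\]
For a component of the Chern character, this is Grothendieck--Riemann--Roch for $\iota$. A flag line is twisted by $\OO(-Y)$ if it belongs to $\E''$, and is unchanged otherwise, so the formula holds for its Chern class too. By the projection formula it passes to products. For $F\in R_D$, invariance under twisting gives $\psi(z)=\varphi(\zeta_--z)$, and \eqref{jump} follows. Hence
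\[
\oint_{\M^+}F-\oint_{\M^-}F=\oint_X(\zeta+u)\delta=\oint_X\varphi(\zeta_-)-\oint_X\varphi(-\zeta_+)+u\oint_X\delta .
\]
The first two integrands on the right are pulled back from $\bP U^-$ and $\bP U^+$. As $r\ge2$, their integrals vanish.

\emph{Step 2: the weights.} Say that a class on $B$ has weight at most $w$ if it is a sum of products $F'(\bE')F''(\bE'')$ with $\wt F'+\wt F''\le w$. By assumption, $\oint_B$ vanishes in weights less than $\dim B$. Our normalization gives $\xi=-x_{q,1}$ for both $\bE'$ and $\bE''$. So the components of $\ch_k(\bE')$ and $\ch_k(\bE'')$ have weight at most $k$, and the Chern classes of their flag lines have weight at most $1$. If $\zeta_\pm$ have weight $1$, then $\delta$ has weight at most $\wt F-1$.

By Grothendieck--Riemann--Roch,
\[
\ch(U^-)=\pi_*\Big(\ch\big((\bE'')^\vee\otimes\bE'\big)\,\big(e^{u+c_1(K)}-1\big)\,\mathrm{td}(C)\Big)+\sum_\ell e^{\ell}.
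\]
The last sum comes from the points of $D$. Each $\ell$ is a difference of Chern classes of flag lines, possibly with $u$ added. The factor $e^{u+c_1(K)}-1$ has no constant term, so $\ch_k(U^-)$ involves $\ch_s((\bE'')^\vee\otimes\bE')$ only for $s\le k$. Thus $\ch_k(U^-)$ has weight at most $k$, and so does the $k$-th Segre class. The same holds for $U^+$.

The push-forward of $\zeta_\pm^a$ from $\bP U^\pm$ to $B$ is a Segre class of index $a-r+1$. So the push-forward of $\delta$ to $B$ has weight at most
\[
\wt F-1-2(r-1)\le\dim B-1,
\]
and $\oint_X\delta=0$.
\end{proof}

\subsection{The Hecke relation}

Fix generic parameters on $D$ and a point $p\notin D$. We abbreviate $x_{p,i}$ to $x_i$; this is consistent, since these are the normalized Chern roots at $p$. Choose $\epsilon>0$ so that parameters at $p$ lying in $[0,\epsilon]$ do not change any of the strict slope inequalities. We call such parameters \emph{small}. Put
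\[
\mathsf e(x_1,\dots,x_n)=\prod_{i<j}(u+x_j-x_i).
\]

\begin{lemma}\label{flag}
For small parameters at $p$ and $G\in R_{D\cup p}$,
\[
\oint_{\M^d_{D\cup p}}\mathsf e(x_1,\dots,x_n)\,G=\oint_{\M^d_D}\ \sum_{\sigma\in S_n}\sigma\bigg(\frac{G}{\prod_{i<j}(x_i-x_j)}\bigg).
\]
\end{lemma}

\begin{proof}
The residue of $\Phi$ at $p$ is an invariant section of a bundle of rank $\binom n2$ with Euler class $\mathsf e(x_1,\dots,x_n)$. Its zero scheme parametrizes points of $\M_D^d$ together with an arbitrary flag in $E_p$. This flag bundle has codimension $\binom n2$, so its class is the Euler class. It remains to apply the usual formula for the push-forward along a flag bundle.
\end{proof}

Let $\tau_x$ be the substitution $\mathsf a_k\mapsto\mathsf a_k-x^{k-1}/(k-1)!$ for $k\ge1$, which fixes all other generators. We define a $\C[u]$-linear operator on $R_D$, of rational Macdonald type, by
\[
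\mathsf HF=\sum_{i=1}^nf(x_i)\prod_{j\ne i}\frac{x_i-x_j+u}{x_i-x_j}\;\tau_{x_i}F,\qquad f(x)=x+\frac{n-1}2u .
\]
The sum is symmetric in the $x_i$, so the denominators cancel. Expanding the partial fraction decomposition of $\prod_j\frac{z-x_j\pm u}{z-x_j}$ at $z=\infty$, and using $\sum x_i=0$, we find
\begin{equation}\label{sums}
\sum_i\prod_{j\ne i}\frac{x_i-x_j\pm u}{x_i-x_j}=n,\qquad
\sum_ix_i\prod_{j\ne i}\frac{x_i-x_j\pm u}{x_i-x_j}=\pm\binom n2u .
\end{equation}

\begin{lemma}\label{invert}
For $n\ge2$ and every $w$, the operator $\mathsf H$ is a bijection of the space of elements of weight at most $w$ in $R_D[u^{-1}]$.
\end{lemma}

\begin{proof}
By \eqref{sums} we have $\mathsf H=n(n-1)u+\mathsf N$, where $\mathsf N$ is obtained from $\mathsf H$ on replacing $\tau_{x_i}$ by $\tau_{x_i}-1$. The operator $\tau_{x_i}-1$ lowers the weight by at least one. The factor $f(x_i)$ raises it by one, and in the product over $j$ the numerator and the denominator have the same weight. So $\mathsf N$ does not raise the weight. It strictly lowers the degree in the variables $\mathsf a_k$, and is therefore locally nilpotent.
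\end{proof}

\begin{proposition}\label{hecke}
Assume Theorem \ref{parvan} in ranks less than $n$, where $n\ge2$, and let $D\ne\emptyset$. If $\wt F<\dim\M^d_D$, then $\oint_{\M^d_D}\mathsf HF=0$.
\end{proposition}

\begin{proof}
After a perturbation which does not change $\M_D^d$, the parameters on $D$ are generic in degree $d-1$ as well. Take an $\epsilon$ which works for both degrees. Consider
\[
G=f(x_1)\,\tau_{x_1}F\cdot\prod_{j>1}\big(u^2-(x_1-x_j)^2\big)\prod_{1<i<j}(x_i-x_j)(u+x_j-x_i).
\]
We have $\wt G\le\wt F+1+n(n-1)\le\dim\M^d_{D\cup p}$. By Proposition \ref{wall}, the integral $I=\oint_{\M^d_{D\cup p}}G$ is the same in all chambers. We compute it in two of them.

For small parameters at $p$, we take the factor $\mathsf e(x_1,\dots,x_n)$ out of $G$. Lemma \ref{flag} gives
\[
I=(n-1)!\oint_{\M_D^d}\mathsf HF .
\]

Next take $a_{p,1}=0$ and $a_{p,2},\dots,a_{p,n}\in(1-\epsilon,1)$. View the flag at $p$ as a chain of sheaves
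\[
E=E^1\supset E^2\supset\dots\supset E^{n+1}=E(-p)\supset E^2(-p),
\]
and start it at $E^2$ instead. This Hecke transformation produces a parabolic Higgs bundle of degree $d-1$. Give it the small parameters $a_{p,2}-1+\epsilon,\dots,a_{p,n}-1+\epsilon,\epsilon$. Then all parabolic slopes change by the same constant. We obtain an equivariant isomorphism onto $\M^{d-1}_{D\cup p}$ with small parameters at $p$.

The flag classes of the transformed family $\widetilde\bE$ are $x_2,\dots,x_n,x_1$, in this order. Moreover
\[
\ch(\widetilde\bE)e^{-\xi}=\ch(\bE)e^{-\xi}-e^{x_1}\otimes\omega,
\]
and $\xi$ is unchanged, so $(\tau_{x_1}F)(\bE)=F(\widetilde\bE)$. We now take the factor $\mathsf e(x_2,\dots,x_n,x_1)$ out of $G$. Lemma \ref{flag} gives
\[
I=(n-1)!\oint_{\M_D^{d-1}}F\cdot\sum_if(x_i)\prod_{j\ne i}\frac{x_i-x_j-u}{x_i-x_j}.
\]
The last sum is zero by \eqref{sums}.
\end{proof}

\subsection{Proof of the vanishing theorems}

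\begin{proof}[Proof of Theorem \ref{parvan}]
For $n=1$ we have $\M^d_D\cong J\times H^0(C,K)$, and $\oint F=u^{-g}\int_JF$. The only generators with a nonzero value are $\mathsf a_1=d$, $\mathsf b_{1,l}\in H^1(J)$ and $\mathsf a_2\in H^2(J)$. So a monomial of weight less than $2g$ has degree less than $2g$ on $J$, and its integral vanishes.

Let $n\ge2$, and assume the theorem in lower ranks. If $D\ne\emptyset$, it follows from Proposition \ref{hecke} and Lemma \ref{invert}, since the integral is $\C[u]$-linear with values in $\C[u,u^{-1}]$. If $D=\emptyset$, Lemma \ref{flag} gives
\[
n!\oint_{\M^d_\emptyset}F=\oint_{\M^d_{\{p\}}}F\,\mathsf e(x_1,\dots,x_n)\prod_{i<j}(x_i-x_j).
\]
Both the weight and the dimension have grown by $n(n-1)$, so the previous case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Tensor product gives a finite \'etale equivariant map
\[
\M(\SL_n)\times T^*J\to\M_\emptyset^d .
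\]
The components of the degree $2k$ part of $\ch(\bE)e^{-c_1(\bE)/n}$ on $\M^d_\emptyset$ are given by elements of $R_\emptyset$ of weight $k$. They pull back to the tautological classes of the first factor. The product $\mathsf b=\mathsf b_{1,1}\cdots\mathsf b_{1,2g}$ has weight $2g$, and it pulls back to a nonzero multiple of the point class of $J$.

Thus, for $x\in\CC_{2N-1}$, the integral $\oint_\M x$ is a constant multiple of $u^g\oint_{\M^d_\emptyset}x\,\mathsf b$. This vanishes by Theorem \ref{parvan}, as $\dim\M^d_\emptyset=2N+2g$.

Finally, apply Kalkman's formula \cite{Ka} (cf.\ \cite[\S3.1]{CHS}) to $\M\times\C$. It expresses the integral over $\cM$ of the image of $x$ as a constant multiple of $\res_{u=0}u^{-1}\oint_\M x\,du$.
\end{proof}

\section{The lifts in rank $2$}\label{sec:two}

Now let $n=2$ and $d=1$, so that $N=3g-3$. We follow the notation of \cite[\S3.2]{CHS}. For an even polynomial $Q(y)$, substitute $y^2=-c_2(\operatorname{End}\bE)$, and let $Q_{(0)}$ and $Q_{(2)}$ be the coefficients of $1$ and $\omega$. We normalize $\alpha$, $\beta$ and $\gamma$ by
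\[
\alpha=[-y^2/2]_{(2)},\qquad\beta=[y^2]_{(0)},\qquad\alpha\beta+4\gamma=[-y^4/4]_{(2)} .
\]
Their weights are $2,2,4$ and their defects are $0,2,2$. Taylor expansion around $y^2=\beta$ gives
\begin{equation}\label{qtwo}
Q_{(2)}=\alpha\,q(\beta)+4\gamma\,q'(\beta)\qquad\text{if }Q'(y)=-y\,q(y^2).
\end{equation}
The remaining generators are $2g$ classes of degree $3$. The group $\Sp(2g,\Z)$ acts on them preserving all intersection numbers \cite[\S3.4]{CHS}, and the invariant polynomials are those in $\alpha,\beta,\gamma,u$. So for an invariant $\widetilde x$ it suffices to test \eqref{enum}, or the top defect equations, on invariant $z$.

\subsection{The $\beta^k$ classes}

Define $\nu=t+\dots\in\C[\beta,u][[t]]$ by
\[
t=\nu\,\frac{1+\beta\nu}{1+u^2\nu},
\]
and put
\[
\Delta=1+2\beta\nu+u^2\beta\nu^2,\qquad
S=\frac{(1+\beta\nu)\,\Delta}{1-u^2\beta\nu^2},\qquad
q=\frac2{\sqrt\beta}\operatorname{artanh}\big(u\nu\sqrt\beta\big).
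\]
All three lie in $\C[\beta,u][[t]]$. We define polynomials $G_k$, of cohomological degree $4k$, by
\[
\sum_{k\ge0}G_k(\alpha,\beta,\gamma,u)\,t^k=S^{g-1}\exp\Big(\alpha q+4\gamma\frac{\partial q}{\partial\beta}\Big),
\]
where the derivative is taken at fixed $t$.

\begin{theorem}\label{beta}
Let $1\le k\le g-1$. Then $G_k|_{u=0}=c_k\beta^k$, where $c_k>0$ is the coefficient of $s^k$ in $(1+s)^g(1-s)^{-(2g-2k-1)}$, and
\[
\int_Z\eta^{3g-3-2k}\,G_k(\alpha,\beta,\gamma,\eta)\,z=0\qquad\text{for all }z\in H^*(Z).
\]
\end{theorem}

\begin{proof}
At $u=0$ and $\beta=1$ we have $q=0$, $t=\nu(1+\nu)$ and $S=(1+\nu)(1+2\nu)$. So
\[
c_k=\res_{\nu=0}\nu^{-k-1}(1+\nu)^{g-k-2}(1+2\nu)^g\,d\nu,
\]
and the substitution $\nu=s/(1-s)$ gives the stated value.

For even polynomials $T$ and $Q$, the integration formula \cite[Theorem 3.3]{CHS} can be written as
\begin{equation}\label{chs}
\oint_\M T_{(0)}e^{Q_{(2)}}=\frac{(-1)^g}2\sum_{y_*\in\{0,\pm u\}}\res_{y=y_*}\ T\cdot\bigg(\frac{\Theta'/\Theta}{u\,y^2(y^2-u^2)}\bigg)^{g-1}\frac{d\Theta}{\Theta^2-1},
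\end{equation}
where $\Theta=e^{Q'}(y-u)/(y+u)$. Fix $T$ and $Q$ with $Q''(0)\ne0$. We will show that
\begin{equation}\label{order}
\oint_\M G_k\,T_{(0)}e^{Q_{(2)}}=O(u^{2k-3g+3}).
\end{equation}
Each Laurent coefficient of the left side is a polynomial in the coefficients of $Q$. So \eqref{order} gives the same bound for $\oint_\M G_kz$, for every $z\in\C[\alpha,\beta,\gamma,u]$. Then $u^{3g-3-2k}\oint_\M G_kz$ has no residue at $u=0$, and Kalkman's formula proves the theorem.

From now on we write $\beta=y^2$, and we define an even series $Q_t$ by $Q_t'=-yq$. Formula \eqref{chs} is linear in $T$ and can be differentiated in the coefficients of $Q$. So it remains true, order by order in $t$, for $TS^{g-1}$ and $Q+Q_t$. Let $\Theta_t$ be the corresponding function and $\Omega_t=\sum\Omega^{(k)}t^k$ the corresponding form. By \eqref{qtwo}, the left side of \eqref{order} is, up to a constant, the sum of the residues of $\Omega^{(k)}$ at $0$ and $\pm u$.

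Since $e^{Q_t'}=(1-u\nu y)/(1+u\nu y)$, we have
\[
\Theta_t=\frac{1+\sigma}{1-\sigma}\cdot\frac{1-s}{1+s},\qquad
\sigma=\tanh\frac{Q'}2=y\rho(\beta),\qquad
s=\frac{uM}y,\qquad M=\frac{1+\beta\nu}{1+u^2\nu}.
\]
Here $\rho(0)\ne0$. Choose $r>0$ such that, on the disc $|y|\le r$, the function $\rho$ is holomorphic and nonzero and $|\sigma|<1$. For small $u\ne0$, the only poles of $\Omega^{(k)}$ in this disc are $0$, $\pm u$, and the two simple roots $\pm y_0$ of $y\sigma=u$, where $\Theta_0=1$. The latter are the Bethe poles of \cite[\S3.5]{CHS}. The integral of $\Omega^{(k)}$ over $|y|=r$ is $O(u^{1-g})$, and $1-g\ge2k-3g+3$. So it remains to bound the residues at $\pm y_0$.

For fixed $u$ and small $t$, the roots $\pm y_0$ move to simple roots $\pm y_0(t)$ of the equation $\sigma=s$. The sum of the two residues of $\Omega^{(k)}$ is the coefficient of $t^k$ in $T\,\Xi^{g-1}$ at $y=y_0(t)$, where
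\[
\Xi=\frac{S\,\Theta_t'/\Theta_t}{u\beta(\beta-u^2)}.
\]
Put $c=tu^2$. From $t=\nu M$ we get $M+c=1+\beta t/M$, that is,
\begin{equation}\label{curve}
ys-\frac{cy}s-u(1-c)=0 .
\end{equation}
Replacing $s$ by $\sigma$ on the left side gives the function
\[
\phi(\beta)=\beta\rho(\beta)-\frac c{\rho(\beta)}-u(1-c).
\]
Hence $\beta_0=y_0(t)^2$ solves $\phi(\beta_0)=0$. By the implicit function theorem, $\beta_0$ is a holomorphic function of $(u,c)$ near $(0,0)$.

Subtracting the $y$-derivative of \eqref{curve} from that of $\phi(y^2)$ gives $(1+c/s^2)(\sigma'-s')=2\phi'(\beta_0)$ at the root. There we also have $\Theta_t'/\Theta_t=2(\sigma'-s')/(1-s^2)$ and $uM=\beta\rho$. Moreover,
\[
1+\frac c{s^2}=\frac\Delta{1+\beta\nu},\qquad
1-s^2=\frac{(\beta-u^2)(1-u^2\beta\nu^2)}{\beta(1+u^2\nu)^2}.
\]
Substituting these identities, we obtain at $\beta=\beta_0$
\[
\Xi=\frac{4\phi'M^2}{u\beta^2(1-s^2)^2}=\frac1{u^3}\cdot\frac{4\phi'\rho^2}{(1-\beta\rho^2)^2}.
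\]
So $u^{3g-3}T\,\Xi^{g-1}$ is a holomorphic function of $(u,tu^2)$. Its coefficient of $t^k$ is divisible by $u^{2k}$, which proves \eqref{order}.
\end{proof}

\begin{remark}
The first two lifts are $G_1=3(g-1)\beta+2\eta\alpha$ and
\[
G_2=\tfrac12(g-1)(9g-20)\beta^2+\eta\big((6g-8)\alpha\beta-8\gamma\big)+2\eta^2\alpha^2+5(g-1)\eta^2\beta+2\eta^3\alpha .
\]
The part of $G_k/c_k$ of weight $2k$ is the polynomial of \cite[Theorem 4.4]{CHS}. The last two terms of $G_2$ are the first corrections of larger defect.
\end{remark}

\subsection{The classes $\beta^{k-h}\gamma^h$}

Let $1\le k\le g-1$ and $0\le h\le k$. As in \cite[\S4.3]{CHS}, the \emph{redundancy range} is given by $3g\ge3k+h+1$. The next theorem contains Conjecture 1 of \cite{CHS}.

\begin{theorem}\label{conjone}
There is a polynomial $F\in\C[\alpha,\beta,\gamma,\eta]$ of degree $4k+2h-2$, homogeneous of defect $2k-2$, such that
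\[
\int_Z\eta^{3g-3-2k}\big(\beta^{k-h}(4\gamma)^h+\eta F\big)z=0
\]
for all monomials $z$ of defect $2k-2$. The class of $F$ in $H^*(Z)$ is unique modulo monomials of larger defect. In the redundancy range, $F$ is unique as a polynomial.
\end{theorem}

\begin{proof}
We use the result of Hausel and Thaddeus \cite{HT} (see also \cite[\S5.3]{HRV1}) that the monomials $\alpha^a\beta^b\gamma^c$ with $a+3b+3c\le3g-3$ are linearly independent in $H^*(\M)$. In particular $x=\beta^{k-h}(4\gamma)^h$ is nonzero. It has $j=4k+2h$ and $w=2k+2h$, and the displayed equations are its top defect equations.

By Theorem \ref{lifts}, and since $\CC_w\cap\eta H=\eta\,\CC_w$, there is a solution $x+\eta F'$ of \eqref{enum} with $F'$ a polynomial of weight at most $w$. Projecting to the $\Sp(2g,\Z)$-invariants, we may take $F'\in\C[\alpha,\beta,\gamma,\eta]$. Its part $F$ of weight $w$ is a solution, by Theorem \ref{lifts}(2). The same statement shows that two solutions satisfy $\eta(F_1-F_2)\in\eta\,\CC_{w-1}H$. This means that $F_1-F_2\in\CC_{w-1}H^*(Z)$.

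Suppose that $F_1-F_2=\eta^eF_0$, where the polynomial $F_0|_{\eta=0}$ is nonzero. As $j\le N+w$, the map $\eta^{e+1}$ is injective on $H_w^{j-2e-2}$. So $F_0\in\CC_{w-1}H$. But $i^*F_0$ is homogeneous of weight $w$, and hence it is zero by (T2). Thus $F_0|_{\eta=0}$ is a relation in $H^*(\M)$. Its monomials $\alpha^a\beta^b\gamma^c$ have $a+b+2c=k+h$ and $b+c\le k-1$, so that
\[
a+3b+3c=k+h+2b+c\le3k+h-2 .
\]
In the redundancy range this is at most $3g-3$, which contradicts their linear independence.
\end{proof}

Finally we evaluate the determinants in the criterion of \cite[\S4.3]{CHS}. They are formed from the discrete heat polynomials
\[
p_l(X,Y)=\res_{t=0}\frac{dt}{t^{l+1}}(1+t)^{Y-2X}(1+2t)^X=\res_{s=0}\frac{ds}{s^{l+1}}(1+s)^X(1-s)^{X-Y+l-1}
\]
by the rule\footnote{The definition of $W_{k,h}$ in \cite{CHS} is printed with $p_k$ in place of $p_{k+h}$. This is a misprint: it would give $W_{1,1}=0$, whereas the formulas in the proof of \cite[Proposition 4.13]{CHS}, including $W_{1,1}(X,Y)=Y$, are those for $p_{k+h}$.}
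\[
W_{k,h}(X,Y)=\det\big(p_{k+h}(X-h+i,Y+j)\big)_{0\le i,j\le h}.
\]
Conjecture 2 of \cite{CHS} asserts that $W_{k,h}(g,3g-k-h-2)>0$ in the redundancy range. It is proved there for $h=1$, and announced for $g\ge k+h+2$.

For a partition $\mu$ and integers $a,b\ge0$, put
\[
s_\mu(a|b)=\det(f_{\mu_i-i+j}),\qquad\text{where}\quad\sum_lf_ls^l=\frac{(1+s)^b}{(1-s)^a}.
\]
This is a hook Schur function with all its variables equal to $1$. It counts the $(a,b)$-semistandard tableaux of shape $\mu$, and it is positive if and only if $\mu_{a+1}\le b$; see \cite{BR} and \cite[I.3 Example 23, I.5 Example 23]{Mac}.

\begin{theorem}\label{conjtwo}
With $\mu=(k,k-1,\dots,k-h)$, we have
\[
W_{k,h}(g,3g-k-h-2)=s_\mu(2g-2k-1\,|\,g-h).
\]
This number is positive in the redundancy range, and zero outside it.
\end{theorem}

\begin{proof}
Put $a=2g-2k-1$, $b=g-h$ and $f=(1+s)^b(1-s)^{-a}$. The $(i,j)$ entry of the matrix is the coefficient of $s^{k+h}$ in $(1-s^2)^i(1-s)^{h-j}f$. Unitriangular row and column operations replace $(1-s^2)^i$ by $(-s^2)^i$, and $(1-s)^{h-j}$ by $(-s)^{h-j}$. The signs cancel in the determinant, which becomes
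\[
\det(f_{k-2i+j})_{0\le i,j\le h}=s_\mu(a|b).
\]
If $a\le h$, then $\mu_{a+1}=k-a$, and the condition $k-a\le b$ reads $3g\ge3k+h+1$. If $a>h$, then $\mu_{a+1}=0\le b$, and we are in the redundancy range because $3(g-k)>a>h$.
\end{proof}

\end{document}
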